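\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheoremstyle{para}{4pt}{4pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[subsection]{}
\numberwithin{equation}{subsection}
\setlist[enumerate]{label={\upshape(\roman*)}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pd}{proj.dim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\gr}{gr}
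\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sB}{\mathscr B}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sO}{\mathscr O}
\newcommand{\sX}{\mathscr X}
\newcommand{\wt}{\widetilde}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}

\begin{document}

\title{Purity and Auslander's criterion over singular bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the purity of the branch locus, and Auslander's freeness criterion that underlies it, need no regularity of the base. Over any Noetherian ring, a finite reflexive module $M$ of finite projective dimension is projective as soon as $\End(M)$ is a direct summand of a finite sum of copies of $M$. For any finite type morphism of finite flat dimension, not necessarily quasi-finite, the maximal points of the non-\'etale locus have depth at most one. For finite algebras, we also prove purity in finite complete intersection dimension, which contains Grothendieck's theorem for complete intersections. All results hold in every characteristic. The proofs trivialize the relevant object over an absolute integral closure and then test depths against a big Cohen--Macaulay algebra.

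\medskip\noindent
\textbf{R\'esum\'e.} (Puret\'e et crit\`ere d'Auslander sur les bases singuli\`eres) Nous \'etendons le crit\`ere de libert\'e d'Auslander aux modules de dimension projective finie sur un anneau noeth\'erien quelconque. Nous d\'emontrons la puret\'e du lieu de ramification pour les morphismes de type fini et de Tor-dimension finie, ainsi qu'une variante pour les alg\`ebres finies de dimension d'intersection compl\`ete finie.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{pp}[Purity and homological dimension]\label{intro-problem}
By the theorem of Zariski and Nagata \cite{Zar58,Nag59}, a finite normal cover of a regular scheme that ramifies somewhere already ramifies along a divisor. Auslander derived this from a statement about modules \cite[Theorem~1.3]{Aus62}: for a finite reflexive module $M$ over a regular local ring $A$,
\begin{equation}\label{eq-aus}
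\End_A(M)\simeq M^{\oplus n}\quad\Longrightarrow\quad M\ \text{is free}.
\end{equation}
Both statements fail for the quadratic cone, where the offending modules have infinite projective dimension. Auslander's approach thus raises the following problem.
\begin{quote}
\emph{Do \eqref{eq-aus} and the purity of the branch locus hold over an arbitrary Noetherian base, provided that the module, or the morphism, has finite homological dimension?}
\end{quote}
His proof does not answer this. It cuts by a hyperplane and passes to a reflexive hull, and over a singular ring there is no reason for that hull to have finite projective dimension. Nor can one appeal to the rigidity of $\Tor$, which fails for modules of finite projective dimension \cite{Hei93}. In this article, we answer both parts of the problem affirmatively.
\end{pp}

\begin{pp}[The freeness criterion over arbitrary Noetherian rings]
Let $M$ be a finite reflexive module of finite projective dimension over a Noetherian ring $A$. Theorem~\ref{criterion} states that $M$ is projective whenever
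\[
\End_A(M)\in\add(M),\qquad\text{or}\qquad (M^{\otimes N})^{\vee\vee}\in\add\Bigl(\bigoplus_{0\le j<N}(M^{\otimes j})^{\vee\vee}\Bigr)\ \text{ for some } N\geq 1.
\]
Here $\add(-)$ is the class of direct summands of finite sums of copies. The second condition is modelled on Nori's finite bundles \cite{Nor76}. Our main observation is that vector bundles equipped with such a splitting form an algebraic stack with \emph{finite} diagonal. This produces a finite cover that trivializes $M$ on a punctured spectrum, although $M$ carries no algebra structure. It replaces both the induction by hyperplanes and the count of lengths in \cite{Aus62}.

As an application, Corollary~\ref{hopf} gives purity for Hopf--Galois extensions of finite projective dimension, in particular for torsors under finite locally free group schemes. For torsors over regular bases this is a theorem of Moret-Bailly; see \cite{Mar16}.
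\end{pp}

\begin{pp}[Purity for morphisms of finite flat dimension]
Let $f\colon X\to Y$ be a finite type morphism of Noetherian schemes such that every $\sO_{X,x}$ has finite flat dimension over $\sO_{Y,f(x)}$. By Theorem~\ref{purity},
\[
\depth\sO_{X,x}\le 1\quad\text{for every maximal point $x$ of the non-\'etale locus of $f$.}
\]
If $X$ satisfies $(S_2)$, then $f$ is therefore \'etale once it is so in codimension $\le1$. For regular $Y$ the hypothesis on $f$ is automatic, and we recover at once the Zariski--Nagata theorem and van der Waerden's purity for birational morphisms to regular schemes (\emph{cf.}~\cite[21.12.12]{EGAIV4}).

The case of finite $f$ has a history. Homological approaches to purity were developed after Auslander by Griffith \cite{Gri87}, and, to our knowledge, finite extensions of finite projective dimension were treated under additional hypotheses by Kantorovitz. Given Andr\'e's theorem \cite{And18}, the finite case is a short consequence of the depth argument in \S\ref{sec-depth}, and it may be known to experts. That argument alone gives neither the freeness criterion nor the case of positive dimensional fibres. For the latter, we show that the functions on a fibre acquire roots of all orders, which forces the fibre to be \'etale.
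\end{pp}

\begin{pp}[Purity in finite complete intersection dimension]
Grothendieck extended purity to complete intersections of dimension at least three \cite[Expos\'e~X, Th\'eor\`eme~3.4]{SGA2}. Here too, the hypothesis may be moved from the ring to the cover. Let $A$ be a Noetherian local ring with $\depth A\ge3$, and let $B$ be a finite $A$-algebra with $\depth_AB\geq 2$ that is \'etale over the punctured spectrum. Theorem~\ref{purity-ci} gives
\[
\text{CI-dim}_A(B)<\infty\quad\Longrightarrow\quad B\ \text{is \'etale over } A,
\]
where CI-dim is the complete intersection dimension of Avramov--Gasharov--Peeva \cite{AGP97}. The examples in \S\ref{examples} show that our depth bounds are sharp.
\end{pp}

\begin{pp}[Notations and conventions]
Rings are commutative, except for the Hopf algebras and comodule algebras of Corollary~\ref{hopf}. For a Noetherian local ring $(A,\fm,k)$, we set $U_A:=\Spec A\setminus\{\fm\}$. For an $A$-module or a bounded complex $N$, with no finiteness assumption, we set
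\[
\depth_AN:=\inf\{i\mid \Ext^i_A(k,N)\ne0\}=\inf\{i\mid H^i_\fm(N)\ne0\}.
\]
Thus a module $N$ has depth $\ge2$ if and only if $N\xrightarrow{\sim}\Gamma(U_A,\wt N)$. If $\depth A\ge2$, then $U_A$ is nonempty and connected, because its ring of functions is the local ring $A$.
\end{pp}

\section{Depths and big Cohen--Macaulay algebras}\label{sec-depth}

The aim of this section is Proposition~\ref{key}, which detects freeness over an absolute integral closure. The technique of testing finite resolutions against big Cohen--Macaulay modules is due to Hochster. We begin with the Auslander--Buchsbaum formula in the form given by Foxby and Iyengar (see \cite{Iye99}), and with a version of the Peskine--Szpiro acyclicity lemma.

\begin{lem}\label{AB}
Let $(A,\fm,k)$ be a Noetherian local ring, $M$ an $A$-module of finite flat dimension with $M\ne\fm M$, and $N$ an $A$-module of finite depth. Set $r:=\max\{i\mid\Tor_i^A(k,M)\ne0\}$.
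\begin{enumerate}
\item We have $\depth_A(M\Lotimes_AN)=\depth_AN-r$. In particular, $\depth_AM=\depth A-r$.
\item Assume that $\depth_AN\ge\depth A$ and that $\Tor_i^A(M,N)$ is $\fm$-power torsion for all $i>0$. Then these $\Tor$ modules vanish, and
\[
\depth_A(M\otimes_AN)\ge\depth_AM.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The module $k$ has a resolution by finite free modules and $M$ has a bounded flat resolution, so
\[
\RHom_A(k,M\Lotimes_AN)\simeq M\Lotimes_A\RHom_A(k,N)\simeq(M\Lotimes_Ak)\otimes_k\RHom_A(k,N).
\]
The lowest nonzero cohomology of the right side lies in degree $\depth_AN-r$. This proves (i).

In (ii), the complex $K:=M\Lotimes_AN$ has depth $\ge\depth_AM\geq0$ by (i). Let $s$ be maximal with $H_s(K)\ne0$. If $s>0$, then $H_s(K)$ is $\fm$-power torsion, so $\Ext^{-s}_A(k,K)=\Hom_A(k,H_s(K))\ne0$, a contradiction. Hence $K\simeq M\otimes_AN$.
\end{proof}

\begin{pp}[Absolute integral closures]\label{plus}
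For a complete Noetherian local ring $Q$, we fix a prime $\fp$ with $\dim Q/\fp=\dim Q$. We let $Q^+$ be the integral closure of $Q/\fp$ in an algebraic closure of its fraction field. It is the filtered union of complete normal local domains $Q_i$ that are finite over $Q/\fp$. Hence $Q^+$ is a normal local domain, and its residue field is an algebraic closure of that of $Q$. For a $Q$-scheme $T$, we write $T^+:=T\times_{\Spec Q}\Spec Q^+$. We use the following facts.
\begin{enumerate}
\item If $\dim Q\ge2$, then $\Gamma(U_Q^+,\sO)=Q^+$. Indeed, every $Q_i$ has depth $\ge2$.
\item A finite surjection onto a nonempty open subscheme of $\Spec Q^+$ has a section. Indeed, a dominant reduced irreducible component is finite and birational over a normal scheme.
\item A quasi-compact \'etale $Q^+$-scheme is a finite disjoint union of normal integral schemes whose function field is the fraction field of $Q^+$. Indeed, it is normal, and its maximal points form its generic fibre, which is finite. Consequently, its global functions have roots of all orders, and finite \'etale covers of open subschemes of $\Spec Q^+$ are split.
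\end{enumerate}
\end{pp}

The one deep input of this article is the following theorem of Hochster--Huneke \cite{HH92,HH95} and Andr\'e \cite{And18}: \emph{every complete Noetherian local domain $(D,\fm_D)$ has an algebra $C$ with $\fm_DC\ne C$ on which every system of parameters of $D$ is a regular sequence.} (To pass from one system of parameters to all of them, one completes; see \cite[Corollary~8.5.3]{BH98}.) We need it in the following well-known form.

\begin{lem}\label{bigCM}
For a complete Noetherian local ring $(Q,\fn)$, there is a $Q^+$-algebra $C$ with $\fn C\neq C$ on which every system of parameters of $Q$ is a regular sequence. In particular, $\depth_QC=\dim Q\ge\depth Q$.
\end{lem}

\begin{proof}
Choose an algebra $C_i$ as above for each $Q_i$. Choose an ultrafilter on the index set that contains all the sets $\{j\mid j\ge i\}$. The ultraproduct $C$ of the $C_i$ is a $Q^+$-algebra. A system of parameters of $Q$ is one of each $Q_i$, so the required properties pass to $C$ by \L o\'s's theorem. The quotient of $C$ by a system of parameters is nonzero and killed by a power of $\fn$. It thus has depth zero, which gives the last claim.
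\end{proof}

\begin{prop}\label{key}
Let $(Q,\fn,k)$ be a complete Noetherian local ring, let $I\subset\fn$ be generated by a possibly empty regular sequence, and assume that $A:=Q/I$ has depth $\ge2$. A finite $A$-module $M$ is free if it satisfies the following conditions:
\begin{enumerate}
\item $\pd_QM<\infty$ and $\depth_AM\ge2$;
\item $M$ is locally free on $U_A$;
\item the pullback of $M$ to $U_A^+=U_A\times_{\Spec Q}\Spec Q^+$ is free.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $M\ne0$. Take $C$ as in Lemma~\ref{bigCM}. The regular sequence generating $I$ is part of a system of parameters of $Q$. Hence $\Tor^Q_i(A,C)=0$ for $i>0$, and $\depth_Q(C/IC)=\dim A\ge2$. By (ii), the modules $\Tor_i^Q(M,C)$ with $i>0$ are then supported at $\fn$. Lemma~\ref{AB}~(ii) gives $\depth_Q(M\otimes_QC)\ge2$.

As $U_A$ is connected, $M$ has constant rank $n$ on it. We base change the trivialization in (iii) along $Q^+\to C$ and take sections:
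\[
M\otimes_QC\simeq\Gamma\bigl(U_A,\wt{M\otimes_QC}\bigr)\simeq\Gamma\bigl(U_A,\wt{C/IC}\bigr)^{\oplus n}\simeq(C/IC)^{\oplus n}.
\]
These isomorphisms are $C$-linear. Tensoring with a residue field of the nonzero ring $C/\fn C$, we find that $\dim_k(M\otimes_Qk)=n$. So there is a surjection $A^{\oplus n}\twoheadrightarrow M$. It is bijective on $U_A$ for rank reasons, so its kernel lies in $H^0_\fn(A)=0$.
\end{proof}

\section{Auslander's criterion in finite projective dimension}

In this section we prove the following extension of \eqref{eq-aus}.

\begin{thm}\label{criterion}
Let $A$ be a Noetherian ring and $M$ a finite reflexive $A$-module of finite projective dimension. Then $M$ is projective if one of the following holds:
\begin{enumerate}
\item $\End_A(M)\in\add(M)$;
\item $(M^{\otimes N})^{\vee\vee}\in\add\bigl(\bigoplus_{0\le j<N}(M^{\otimes j})^{\vee\vee}\bigr)$ for some $N\ge1$.
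\end{enumerate}
\end{thm}

The task is to verify condition (iii) of Proposition~\ref{key}.

\begin{pp}[Tensor-finite bundles]
We call a vector bundle $\sE$ on a scheme \emph{tensor-finite} if
\[
\sE^{\otimes N}\in\add\Bigl(\bigoplus_{0\le j<N}\sE^{\otimes j}\Bigr)\quad\text{for some } N\ge1.
\]
\end{pp}

\begin{lem}\label{end-finite}
A vector bundle $\sE$ with $\sE\otimes\sE^\vee\in\add(\sE)$ satisfies $\sE^{\otimes2}\in\add(\sE)$, so it is tensor-finite.
\end{lem}

\begin{proof}
Set $\sF:=\sE\otimes\sE^\vee$. Since $\sF$ is self-dual, we also have $\sF\in\add(\sE^\vee)$, whence $\sE\otimes\sF\in\add(\sF)$. Coevaluation and evaluation make $\sE$ a direct summand of $\sE\otimes\sF$, so $\sE\in\add(\sF)$. Therefore,
\[
\sE\otimes\sE\in\add(\sE\otimes\sF)\subset\add(\sF)\subset\add(\sE).\qedhere
\]
\end{proof}

\begin{pp}[The stack of splittings]\label{stack}
Fix integers $r,N,n\ge1$. Let $G:=\GL_{r,\mathbf Z}$ act on
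\[
V:=\mathbf Z^{\oplus r}\qquad\text{and}\qquad W:=\Bigl(\bigoplus_{0\le j<N}V^{\otimes j}\Bigr)^{\oplus n},
\]
and write $g_W$ for the action of $g$ on $W$. Let $H$ be the affine $\mathbf Z$-scheme of finite type that parametrizes pairs of linear maps
\[
\iota\colon V^{\otimes N}\to W,\qquad \rho\colon W\to V^{\otimes N}\qquad\text{with}\qquad\rho\iota=\mathrm{id}.
\]
The group $G$ acts on $H$ by
\[
g\cdot(\iota,\rho):=\bigl(g_W\,\iota\,(g^{\otimes N})^{-1},\ g^{\otimes N}\rho\,g_W^{-1}\bigr).
\]
The quotient stack $\sX:=[H/G]$ classifies vector bundles $\sE$ of rank $r$ together with maps that exhibit $\sE^{\otimes N}$ as a direct summand of $(\bigoplus_{j<N}\sE^{\otimes j})^{\oplus n}$.
\end{pp}

\begin{lem}\label{cover}
The stack $\sX$ has finite diagonal, and there is a finite surjective morphism $Z\to\sX$ from an affine scheme $Z$.
\end{lem}

\begin{proof}
For the first claim, we must show that
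\[
G\times H\to H\times H,\qquad(g,h)\mapsto(g\cdot h,h)
\]
is finite. It is affine and of finite type, so it suffices to check the valuative criterion of properness.

Let $\mathcal O$ be a valuation ring with fraction field $K$ and valuation $|\cdot|$, written multiplicatively. Let $(\iota,\rho),(\iota',\rho')\in H(\mathcal O)$ and $g\in G(K)$ satisfy $g\cdot(\iota,\rho)=(\iota',\rho')$. Then $\iota'g^{\otimes N}=g_W\iota$, so
\[
g^{\otimes N}=\rho'\,g_W\,\iota.
\]
For a matrix over $K$, let $\|\cdot\|$ denote the largest value of an entry. This is submultiplicative, and $\|g^{\otimes j}\|=\|g\|^j$. As $\rho'$ and $\iota$ have entries in $\mathcal O$, we obtain
\[
\|g\|^N\le\|g_W\|=\max_{0\le j<N}\|g\|^j.
\]
Hence $\|g\|\le1$. Exchanging the two points of $H$ gives $\|g^{-1}\|\le1$, so $g\in G(\mathcal O)$.

For the second claim, we use two known results.
\begin{itemize}
\item An algebraic stack of finite type over a Noetherian scheme that has finite diagonal admits a finite surjective morphism from a scheme \cite[Theorem~2.7]{EHKV01}.
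\item A finite type $\mathbf Z$-scheme that carries a $\GL_r$-torsor with affine total space is affine. This follows from the geometric reductivity of $\GL_r$ \cite{Ses77}; see \cite[Theorem~4.3.1 and \S9]{Alp14}.
\end{itemize}
The first result provides a finite surjection $Z\to\sX$. The $G$-torsor $Z\times_{\sX}H\to Z$ has total space finite over $H$, hence affine. By the second result, $Z$ is affine.
\end{proof}

\begin{prop}\label{local-criterion}
Let $A$ be a Noetherian local ring and $M$ a finite $A$-module with $\pd_AM<\infty$ and $\depth_AM\ge2$. If $\sE:=\wt M|_{U_A}$ is a tensor-finite vector bundle, then $M$ is free.
\end{prop}

\begin{proof}
We may assume that $M\ne0$ and, by faithfully flat base change, that $A$ is complete. Lemma~\ref{AB}~(i) gives $\depth A\ge2$. So $\sE$ has constant rank $r$, and $r\geq 1$ because $M=\Gamma(U_A,\sE)$.

For suitable $N$ and $n$, the bundle $\sE$ is the pullback of the universal bundle along a morphism $U_A\to\sX$, with $\sX$ as in \S\ref{stack}. Take $Z$ as in Lemma~\ref{cover}. The projection $U_A^+\times_{\sX}Z\to U_A^+$ is finite and surjective, so it has a section by \S\ref{plus}~(ii). Since $Z$ is affine, \S\ref{plus}~(i) shows that the resulting morphism $U_A^+\to Z$ extends to $\Spec A^+$.

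Thus the pullback of $\sE$ to $U_A^+$ extends to a vector bundle over the local ring $A^+$, so it is free. We conclude by Proposition~\ref{key} with $Q=A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
The hypotheses are stable under localization. Suppose that $M$ is not projective. After localizing at a maximal point of its non-free locus, $A$ is local, and $M$ is locally free on $U_A$ but not free.

Being a dual, $M$ is the kernel of a map of finite free modules, so $\depth_AM\ge\min(2,\depth A)$. On the other hand, $\depth_AM<\depth A$ by Lemma~\ref{AB}~(i). Hence $\depth_AM\ge2$. The bundle $\wt M|_{U_A}$ is tensor-finite: in case (ii) by definition, and in case (i) by Lemma~\ref{end-finite}. By Proposition~\ref{local-criterion}, $M$ is free, a contradiction.
\end{proof}

\begin{pp}[Hopf--Galois extensions]
Let $\mathcal H$ be a Hopf $A$-algebra that is finite projective over $A$. Let $B$ be a module-finite $\mathcal H$-comodule $A$-algebra, with coaction $\delta$. Neither is assumed to be commutative. We say that $B$ is \emph{Galois} at a prime $\fp\subset A$ if $B_\fp$ is a nonzero free $A_\fp$-module and the map
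\[
\mathrm{can}\colon B\otimes_AB\to B\otimes_A\mathcal H,\qquad b\otimes b'\mapsto(b\otimes1)\,\delta(b')
\]
is bijective at $\fp$. In the commutative case, this says that $\Spec B_\fp$ is a torsor under $\Spec \mathcal H_\fp$.
\end{pp}

\begin{cor}[Purity for Hopf--Galois extensions]\label{hopf}
Let $A$ be a Noetherian local ring, and let $B\ne0$ be as above with $\pd_AB<\infty$ and $\depth_AB\ge2$. If $B$ is Galois at every point of $U_A$, then it is Galois at the closed point.
\end{cor}

\begin{proof}
On $U_A$, the map $\mathrm{can}$ identifies $\wt B^{\otimes2}$ with a sum of copies of $\wt B$. So $B$ is free by Proposition~\ref{local-criterion}. Now $\mathrm{can}$ is a map of modules of depth $\ge2$ that is bijective on $U_A$, hence it is bijective.
\end{proof}

\section{Purity for morphisms of finite flat dimension}

We turn to the branch locus. As the morphism need not be quasi-finite, there is no finite module to which Proposition~\ref{key} could apply. Instead, we exploit the ring structure of the algebra $C$.

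\begin{thm}[Purity of the branch locus]\label{purity}
Let $f\colon X\to Y$ be a finite type morphism of Noetherian schemes, and let $x\in X$. Assume that
\begin{enumerate}
\item $\sO_{X,x}$ has finite flat dimension over $\sO_{Y,f(x)}$;
\item $\depth\sO_{X,x}\ge2$; and
\item $f$ is \'etale at every generization of $x$ other than $x$.
\end{enumerate}
Then $f$ is \'etale at $x$.
\end{thm}

\begin{proof}
\textbf{Preliminary reductions.} We may assume that $Y$ is the spectrum of a local ring $(A,\fm,k)$ with closed point $f(x)$, and that $X=\Spec B_0$. Write $(B,\fn)$ for $\sO_{X,x}$. After base change to the completion of $A$, there is a unique point above $x$, and its local ring has the same completion as $B$. So this base change preserves (i)--(iii). The conclusion descends along it, so we may assume that $A$ is complete.

A point at which $f$ is \'etale is closed in its fibre. By (iii), $x$ is therefore a maximal point of its fibre. In other words,
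\[
\Phi:=B/\fm B
\]
is Artinian, and it is the localization of $\Phi_0:=B_0/\fm B_0$ at a minimal prime. In particular, $U_B$ is the preimage of $U_A$ in $\Spec B$, and the depth of a $B$-module is the same over $A$ as over $B$.

\smallskip
\textbf{Step 1: extracting roots.} Let $C$ be an $A^+$-algebra as in Lemma~\ref{bigCM}. By (iii), the $B$-modules $\Tor_i^A(B,C)$ with $i>0$ are supported at $\fn$, so they are $\fm$-power torsion. Lemma~\ref{AB}~(ii) gives $\depth_A(B\otimes_AC)\ge2$, that is,
\[
B\otimes_AC\simeq\Gamma(U_B\times_{\Spec A}\Spec C,\sO).
\]
Let $X_{\mathrm{et}}\subset X$ be the open locus where $f$ is \'etale. By (iii), the map $U_B\to X$ lands in $X_{\mathrm{et}}$. Hence the natural map $B_0\otimes_AA^+\to B\otimes_AC$ factors through $\Gamma(X_{\mathrm{et}}^+,\sO)$. By \S\ref{plus}~(iii), every element of the latter ring has roots of all orders.

Choose a homomorphism $C/\fm C\to\kappa$ to an algebraically closed field. The image of $A^+$ in $\kappa$ is an algebraic closure $\bar k$ of $k$. Applying $B\otimes_AC\to\Phi\otimes_k\kappa$, we deduce that
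\begin{equation}\label{roots}
\text{every element of $\Phi_0\otimes_k\bar k$ has roots of all orders in $\Phi\otimes_k\kappa$.}
\end{equation}

\smallskip
\textbf{Step 2: $f$ is quasi-finite at $x$.} Let $L$ be the residue field of $\Phi\otimes_k\kappa$ at a minimal prime. It is a finitely generated extension of $\kappa$, generated by the image of $\Phi_0$. Its transcendence degree over $\kappa$ equals that of $B/\fn$ over $k$.

An element of $L\setminus\kappa$ has positive value under some discrete valuation of $L$, so it cannot have roots of all orders. By \eqref{roots}, the image of $\Phi_0$ thus lies in $\kappa$, and $L=\kappa$. So $B/\fn$ is finite over $k$, and $x$ is isolated in its fibre. Consequently, $\Phi$ is a finite $k$-algebra and a quotient of $\Phi_0$.

\smallskip
\textbf{Step 3: $f$ is unramified at $x$.} Set $N:=\dim_k\Phi$, and let $b\in\Phi\otimes_k\bar k$ be nilpotent. By \eqref{roots}, we have $b=c^N$ with $c\in\Phi\otimes_k\kappa$. Then $c$ is a nilpotent element of an $N$-dimensional $\kappa$-algebra, so $b=0$. Thus $\Phi$ is geometrically reduced, and so it is a finite separable field extension of $k$.

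\smallskip
\textbf{Step 4: $f$ is flat at $x$.} By the local structure of unramified morphisms \cite[18.4.7]{EGAIV4}, we have $B=A'/J$, where $A'$ is a local ring of an \'etale $A$-algebra at a prime above $\fm$. Let $\fq\in U_{A'}$ contain $J$. Both $A'_\fq$ and $B_\fq$ are essentially \'etale over $A$, so the surjection $A'_\fq\to B_\fq$ is flat, and $J_\fq=0$.

It follows that $U_B$ is an open and closed subscheme of $U_{A'}$, and it is nonempty by (ii). By Lemma~\ref{AB}~(i),
\[
\depth A'=\depth A\ge\depth B\ge2.
\]
So $U_{A'}$ is connected, and $U_B=U_{A'}$. Finally, $J\subset H^0_\fm(A')=0$.
\end{proof}

Applying the theorem at the maximal points of the non-\'etale locus, we get its global form.

\begin{cor}
Let $f\colon X\to Y$ be a finite type morphism of Noetherian schemes that has finite flat dimension at every point. If $X$ satisfies $(S_2)$, then every irreducible component of the non-\'etale locus of $f$ has codimension $\le1$ in $X$. \qed
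\end{cor}

\section{Purity in finite complete intersection dimension}

\begin{pp}[Complete intersection dimension]\label{cidim}
Let $A$ be a Noetherian local ring. Following \cite{AGP97}, a finite $A$-module $M$ has \emph{finite CI-dimension} if there are local maps of Noetherian local rings
\[
A\to A'\twoheadleftarrow Q
\]
such that $A\to A'$ is flat, $\Ker(Q\to A')$ is generated by a regular sequence, and $\pd_Q(M\otimes_AA')<\infty$. This holds if $\pd_AM<\infty$. It also holds for every $M$ if $A$ is a complete intersection.
\end{pp}

\begin{thm}\label{purity-ci}
Let $(A,\fm)$ be a Noetherian local ring with $\depth A\ge3$. Let $B$ be a finite $A$-algebra of finite CI-dimension with $\depth_AB\ge2$. If $B$ is \'etale over $U_A$, then it is \'etale over $A$.
\end{thm}

To trivialize $B$ over $Q^+$, we first spread it out to a neighbourhood in $\Spec Q$. The argument is Grothendieck's formal Lefschetz method (\emph{cf.}~\cite[Expos\'es~IX--X]{SGA2}).

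\begin{lem}\label{lift}
Let $Q$ be a complete Noetherian local ring, and let $I\subset Q$ be generated by a regular sequence. Assume that $A:=Q/I$ has depth $\ge3$. Let $B$ be a finite $A$-algebra of depth $\ge2$ that is \'etale over $U_A$. Then there is a finite $Q$-algebra $B'$, \'etale over an open subset of $\Spec Q$ containing $U_A$, such that $B'/IB'$ and $B$ are isomorphic over $U_A$.
\end{lem}

\begin{proof}
Write $U:=U_A$ and let $\fm$ be the maximal ideal of $A$. The graded ring $S:=\bigoplus_nI^n/I^{n+1}$ is a polynomial ring over $A$. The finite \'etale $\sO_U$-algebra $\sB_0:=\wt B|_U$ lifts uniquely to a finite \'etale algebra $\sB_n$ over $U_{Q/I^{n+1}}$. We have exact sequences
\[
0\to\sB_0\otimes_AS_n\to\sB_n\to\sB_{n-1}\to0,
\]
where $\sB_{-1}:=0$. We set $B':=\varprojlim_n\Gamma(U,\sB_n)$.

We have $\Gamma(U,\sB_0)=B$, and we claim that $E:=H^1(U,\sB_0)=H^2_\fm(B)$ has finite length. Indeed, $B$ is locally free on $U$. So for every $a\in\fm$, multiplication by some power of $a$ on $B$ factors through a finite free module. As $H^2_\fm(A)=0$, a power of $\fm$ kills the Artinian module $E$.

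\smallskip
\emph{The cokernel of $B'\to B$ has finite length.} Consider the connecting maps
\[
\partial_n\colon\Gamma(U,\sB_{n-1})\to E\otimes_AS_n.
\]
Multiplication by $a\in I^m$ induces maps $\sB_j\to\sB_{j+m}$, and $\partial_{n+m}(as)=\bar a\,\partial_n(s)$, where $\bar a\in S_m$ is the class of $a$. So the images of the $\partial_n$ form a graded submodule of the finite $S$-module $E\otimes_AS$. This submodule is generated in degrees $\le e$ for some $e$.

For $n>e$, every element of the image of $\partial_n$ is then of the form $\partial_n(s')$ with $s'\in\Gamma(U,I^{n-e}\sB_{n-1})$. Hence every section of $\sB_{n-1}$ lifts to $\sB_n$ after a correction by a section of $I^{n-e}\sB_{n-1}$. Starting from $s\in\Gamma(U,\sB_e)$ and correcting for $n=e+1,e+2,\dots$, we obtain an element of $B'$ with the same image in $B$ as $s$. Finally, the cokernel of $\Gamma(U,\sB_e)\to B$ has finite length because $E$ does.

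\smallskip
\emph{The algebra $B'$ is finite over $Q$.} Filter $B'$ by $F^n:=\Ker(B'\to\Gamma(U,\sB_{n-1}))$. Then $\gr_FB'$ is a graded $S$-submodule of $B\otimes_AS$. So it is generated by the classes of finitely many elements $b_j\in F^{n_j}$. Since the filtration is separated and $Q$ is $I$-adically complete, successive approximation gives
\begin{equation}\label{good}
F^n=\sum_jI^{\max(n-n_j,0)}\,b_j\qquad\text{for all }n\ge0.
\end{equation}
In particular, $B'=F^0$ is finite over $Q$.

\smallskip
\emph{Conclusion.} Let $\fq\in U$. By the first step, $(\gr^0_FB')_\fq=B_\fq$. Hence $(\gr_FB')_\fq=B_\fq\otimes_AS$, which is generated in degree zero. This gives $F^n_\fq=I^nB'_\fq+F^m_\fq$ for all $m\ge n$, so $F_\fq^n=I^nB'_\fq$ by \eqref{good}. Therefore,
\[
B'_\fq/IB'_\fq\simeq B_\fq\qquad\text{and}\qquad\gr_IB'_\fq\simeq B_\fq\otimes_AS.
\]
By the local criterion of flatness, $B'_\fq$ is flat over $Q_\fq$. It is then \'etale, since it is so modulo $I$. The locus in $\Spec Q$ over which the finite algebra $B'$ is \'etale is open, so the lemma follows.
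\end{proof}

\begin{proof}[Proof of Theorem~\ref{purity-ci}]
Choose $A\to A'\twoheadleftarrow Q$ for $B$ as in \S\ref{cidim}. We localize $A'$ at a minimal prime over $\fm A'$, localize $Q$ accordingly, and complete both rings. Then $A'/\fm A'$ is Artinian. So base change to $A'$ preserves the depths and the \'etaleness over the punctured spectrum. By faithfully flat descent, we may assume that $A=A'=Q/I$ with $Q$ complete and $\pd_QB<\infty$.

By Lemma~\ref{lift}, the cover of $U_A$ defined by $B$ extends to a finite \'etale cover of an open subscheme $T\subset\Spec Q$. This cover splits over $T^+$ by \S\ref{plus}~(iii), so the pullback of $B$ to $U_A\times_{\Spec Q}\Spec Q^+$ is free. By Proposition~\ref{key}, $B$ is a free $A$-module. Its discriminant is invertible on $U_A$, hence also in $A=\Gamma(U_A,\sO)$. Thus $B$ is \'etale.
\end{proof}

\begin{pp}[Examples]\label{examples}
Let $k$ be a field of characteristic $\ne2$.
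\begin{enumerate}
\item Take $A=k[[x^2,xy,y^2]]$ and $B=k[[x,y]]$. Then $B$ is reflexive of depth two, it is \'etale over $U_A$, and $\End_A(B)\simeq B^{\oplus2}$. Yet it is not free. As $A$ is a hypersurface, finite CI-dimension does not suffice in Theorems~\ref{criterion} and~\ref{purity}, and the bound $\depth A\ge3$ in Theorem~\ref{purity-ci} is sharp.
\item Take $A=k[[x,y,z]]$ and $B=A\times_kA$. Then $B$ has finite projective dimension and depth one, and it is \'etale exactly over $U_A$. So the bound $\depth B\ge2$ is sharp in Theorems~\ref{purity} and~\ref{purity-ci}.
\item Let $A$ be the local ring of the cone $xy=zw$ at its vertex. Let $B$ be the local ring of a small resolution at the generic point of the exceptional curve. Then $A$ is a hypersurface of depth three, $B$ has depth two, and $A\to B$ is \'etale on $U_B$ but is not quasi-finite. So Theorem~\ref{purity-ci}, in contrast to Theorem~\ref{purity}, does not extend to arbitrary morphisms of finite type.
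\end{enumerate}
\end{pp}

\end{document}
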